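\documentclass[11pt,reqno,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\me}{\mathsf e}
\newcommand{\mq}{\mathsf q}
\newcommand{\mb}{\mathsf b}
\newcommand{\fr}{\mathrm{free}}

\begin{document}
\title{\bf Dynamical large deviations for the KMP model\\
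and for consistent exchange models on the ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the full dynamical large deviation principle, jointly for energy and
current, for the one-dimensional Kipnis--Marchioro--Presutti (KMP) model on the
ring. The rate function is the action predicted by macroscopic fluctuation
theory. The upper and lower bounds match on all paths, including those which
concentrate a finite amount of energy at a point.

The theorem holds for a class of linear exchange models whose moments are
governed by consistent particle systems. These models need not be reversible,
and no invariant measure enters the proof. The one-particle system shows that
concentrated energy carries no current at finite cost, and the two-particle
system identifies the mobility. For the lower bound we show that every path of
finite action can be approximated, together with its action, by smooth paths.
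\end{abstract}

\section{Introduction}

Macroscopic fluctuation theory \cite{MFT} derives the non-equilibrium behaviour
of a diffusive system from one assertion. In a chain of $N$ sites, the
probability of a given evolution of the density $\rho$ and the current $j$
should be
\begin{equation}\label{mft}
\exp\Big(-N\iint\frac{(j+\partial_x\rho)^2}{4\chi(\rho)}\,dx\,dt+o(N)\Big),
\end{equation}
where $\chi$ is the mobility and the diffusivity has been set to one. This is a
theorem for the exclusion process \cite{KOV,BDGJL}, and a corresponding result
holds for Ginzburg--Landau models \cite{DV}.

The standard model of heat conduction is that of Kipnis, Marchioro and Presutti
\cite{KMP}, for which $\chi(\rho)=\rho^2$. Bertini, Gabrielli and Lebowitz
\cite{BGL} wrote down \eqref{mft} for this model and explained in their
Section~3.3 why the usual proof fails: the mobility is unbounded and the
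equilibrium measure has only exponential tails. The same gap is stressed in
\cite{CFFGR}, where it is pointed out that predictions obtained from
\eqref{mft} for such models remain conditional on it. The difficulty is real.
Heydecker \cite{H} has shown that in dimension $d\ge2$ pathological
trajectories occur with finite cost. A path large deviation principle on a
fixed lattice, in the limit of large spin, was obtained in \cite{GS}. To our
knowledge the one-dimensional problem has remained open.

Duality offers a different point of departure. The moments of the KMP model are
governed by a particle system which is consistent in the sense of Carinci,
Giardin\`a and Redig \cite{CGR}: removing a particle commutes with the
dynamics. They use this to obtain recursions for correlations of fixed order,
and they observe that consistency does not require a product invariant measure.
We show that the same structure controls events of probability $e^{-cN}$. Our
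main result, Theorem~\ref{main}, proves \eqref{mft} on the ring for the KMP
model and for a class of linear exchange models with consistent duals. No
reversibility is assumed, and the mobility is given by an explicit formula.

There are two obstacles. The first is that a macroscopic amount of energy can be
gathered at a point with finite cost. The square of the energy is then not
uniformly integrable, and the replacement lemma is not available. We prove
instead that emptying an interval by a factor $e^{-K}$ has a cost proportional
to $K$ times its length. Hence the space-time set where energy concentrates has
zero parabolic length and carries no current. The covering argument is in the
spirit of \cite{CKN}. Away from this set, two exact two-particle identities
take the place of the one-block and two-block estimates.

The second obstacle is the lower bound. It requires approximating a path of
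finite action by smooth paths, a step carried out for other models in
\cite{QRV,BLM,FG}. Here the action is not convex and the density is unbounded,
so mollification alone is not enough. We identify, up to constants, the cost of
joining two profiles in a short time. It grows logarithmically with the
transported energy and is attained by travelling fronts. Such logarithmic
costs were found, within macroscopic fluctuation theory, for large KMP
currents in \cite{ZM}.

Section~\ref{s:def} defines the models and states the theorem.
Section~\ref{s:one} contains the one-particle estimate and exponential
tightness. Section~\ref{s:two} contains the two-particle identities and the
upper bound. The lower bound for smooth paths is in Section~\ref{s:low}, and
the approximation theorem in Section~\ref{s:dens}. Section~\ref{s:end}
completes the proof and gives examples.

\section{Preliminary definitions and main result}\label{s:def}

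\subsection{Exchange models and their consistent duals}

Let $\Lambda$ be a finite measure on the pairs $(U,V)\in[0,1]^2$, and write
$\la\cdot\ra$ for the integral with respect to $\Lambda$. We assume that, for
some $\alpha>0$,
\begin{equation}\label{hyp}
\la U\ra=\la V\ra=1,\qquad \la(U-V)^2\ra>0,\qquad
\la(1-U)^{-\alpha}+(1-V)^{-\alpha}\ra<\infty .
\end{equation}
The first condition excludes a drift and fixes the unit of time.

\begin{definition}[Exchange model]
Each site $i\in\Z/N\Z$ carries an energy $\eta_i\ge0$. Each bond $(i,i+1)$ has
an independent Poisson process of rings with marks $(U,V)$, of intensity
$N^2dt\,\Lambda(dU,dV)$. At a ring, the energy
\[
J_i=U\eta_i-V\eta_{i+1}
\]
is moved from $i$ to $i+1$. We denote by $\PP_N$ the law of the rings and by
$\cL_N$ the generator.
\end{definition}

The KMP model corresponds to $(U,V)=(1-p,p)$ with $p$ uniform in $[0,1]$ and
$\Lambda$ of total mass $2$. We set
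\begin{equation}\label{sigma}
\kappa=\la U(1-U)+V(1-V)\ra>0,\qquad
\sigma=\frac{\la(U-V)^2\ra}{\kappa}=\frac{2-\kappa-2\la UV\ra}{\kappa},
\end{equation}
and
\begin{equation}\label{q}
q_i=\la J_i^2\ra=\la U^2\ra\eta_i^2+\la V^2\ra\eta_{i+1}^2
-2\la UV\ra\eta_i\eta_{i+1}.
\end{equation}
Note that $\la U^2+V^2\ra=2-\kappa$.

Extend the energies and the rings periodically to $\Z$. Given the rings
$\omega$, consider a walker on $\Z$ which, at a ring of $(i,i+1)$, jumps from
$i$ to $i+1$ with probability $U$ and from $i+1$ to $i$ with probability $V$.
If $P^\omega_{s,t}$ is its transition kernel, then
\begin{equation}\label{walk}
\eta_j(t)=\sum_i\eta_i(s)P^\omega_{s,t}(i,j).
\end{equation}
A representation of this kind is used for the KMP model in \cite{DFG}.
Averaging $n$ conditionally independent walkers over $\omega$ gives a
permutation-invariant consistent family in the sense of \cite{CGR}, which by
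\eqref{walk} governs the moments of order $n$. For the KMP model this is the
dual KMP process. We shall only need $n=1$ and $n=2$.

\subsection{Height function and action}

Let $\T=\R/\Z$. Let $\cH$ be the set of nondecreasing right-continuous
functions $h:\R\to\R$ for which $h(x+1)-h(x)$ is constant, with the distance
$\|h-h'\|=\int_0^2|h-h'|\,dx$. Bounded sets of $\cH$ are relatively compact.
The derivative $\pi=\partial_xh$ is a finite measure on $\T$, and we write
$\rho$ for the density of its absolutely continuous part. By monotonicity, for
$\eps\le1/4$,
\begin{equation}\label{mono}
\pi([x-\eps,x+\eps])\le\pi'([x-2\eps,x+2\eps])+\|h-h'\|/\eps .
\end{equation}

\begin{definition}[Height process]
Choose $h_i$ with $h_i-h_{i-1}=\eta_i/N$, and let a ring of $(i,i+1)$ decrease
$h_i$ by $J_i/N$. The height process is
$h^N_t(x)=h_{\lfloor Nx\rfloor}(t)$.
\end{definition}

Thus $\pi^N_t=\partial_xh^N_t=N^{-1}\sum_i\eta_i(t)\delta_{i/N}$ is the
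empirical energy, and $h^N_0-h^N_t$ is the integrated current. We fix $T>0$ and
regard $h^N$ as an element of the Skorokhod space $D([0,T];\cH)$.

\begin{definition}[Action]
Fix $h_0\in\cH$. Suppose that $t\mapsto h_t$ is continuous and starts at
$h_0$, that $\partial_xh=\rho\in L^2((0,T)\times\T)$, and that
\begin{equation}\label{skel}
\partial_th=\partial_x\rho-\rho g
\end{equation}
in distributions for some $g\in L^2((0,T)\times\T)$, taken to vanish where
$\rho=0$. Then we set
\[
I(h)=\frac1{4\sigma}\int_0^T\!\!\int_\T g^2\,dx\,dt .
\]
For all other paths $I(h)=\infty$.
\end{definition}

Since $j=-\partial_th$, this is the action in \eqref{mft} with
$\chi(\rho)=\sigma\rho^2$. It vanishes only on the solution $h^\fr$ of the heat
equation.

\begin{theorem}\label{main}
Assume \eqref{hyp}. Let the initial conditions be deterministic, with
$h^N_0\to h_0$ in $\cH$ and $\int_\T\log\rho_0\,dx>-\infty$. Then $h^N$
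satisfies the large deviation principle in $D([0,T];\cH)$ with speed $N$ and
good rate function $I$. That is, for closed $\mathcal C$ and open $\mathcal O$,
\[
\limsup_{N}\frac1N\log\PP_N(h^N\in\mathcal C)\le-\inf_{\mathcal C}I,\qquad
\liminf_{N}\frac1N\log\PP_N(h^N\in\mathcal O)\ge-\inf_{\mathcal O}I .
\]
\end{theorem}

Let $d(h,h')=\sup_{t\le T}\|h_t-h'_t\|$. For a continuous path $h$ put
\[
I^+(h)=-\lim_{\delta\downarrow0}\limsup_N\frac1N\log\PP_N(d(h^N,h)<\delta),
\]
and define $I^-(h)\ge I^+(h)$ in the same way with $\liminf$. Both functions
are lower semicontinuous. We shall prove exponential tightness and the
inequalities $I^-\le I\le I^+$.

Throughout, $M$ is an upper bound for the total mass $\pi^N(\T)$, so that
$|J_i|\le NM$. We write $A\lesssim B$ for $A\le CB$.

\section{One particle: the cost of emptying an interval}\label{s:one}

In this section we show that it is costly to remove almost all the energy from
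an interval, and we deduce exponential tightness.

Fix $\ell=1/n$ with $n\ge10$, and a time offset $t_0$. A \emph{box} is a set
$B=[s,s+\ell^2]\times[k\ell,(k+1)\ell]$ with $0\le s\in t_0+\ell^2\Z$ and
$k\in\Z/n\Z$. Put $I_B=[(k-\frac12)\ell,(k+\frac32)\ell]$ and
$I_B^+=[(k-2)\ell,(k+3)\ell]$, and define
\[
R_B=\min\Big\{\sum_{j/N\in I_B^+}P^\omega_{t,s+\ell^2}(i,j):\
t\in[s,s+\ell^2],\ i/N\in I_B\Big\},\qquad
m_B=\pi^N_{s+\ell^2}(I_B^+).
\]
A walker which visits $NI_B$ during $[s,s+\ell^2]$ ends in $NI_B^+$ with
probability at least $R_B$, by the strong Markov property. A walker which
crosses the bond $(i,i+1)$ visits $i$. Hence \eqref{walk} gives, for large $N$
and $(t,x),(t',x)\in B$,
\begin{equation}\label{ret}
\pi^N_t(I_B)\le m_B/R_B,\qquad |h^N_{t'}(x)-h^N_t(x)|\le m_B/R_B .
\end{equation}

\begin{lemma}\label{empty}
There are $c,C>0$, depending only on $\Lambda$, such that for every finite
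family $\mathcal B$ of boxes and every $K\ge1$,
\[
\limsup_N\frac1N\log\PP_N\big(R_B\le e^{-K}\ \text{for all }B\in\mathcal B\big)
\le-(cK-C)\,\ell\,|\mathcal B| .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a scalar inequality.} For $z\ge0$ let $X(z)=1-U+Ue^{-z}$ and
$Y(z)=1-V+Ve^{z}$. For $0<p\le\alpha$ let
\[
A_+(z)=\la X(z)^{-p}-1\ra\ge0,\qquad A_-(z)=\la1-Y(z)^{-p}\ra\ge0 .
\]
Clearly $A_-(z)\lesssim z\wedge1$. We claim that for small $p$
\begin{equation}\label{scalar}
A_+(z)-A_-(z)\le-c\,(z\wedge1)^2 .
\end{equation}
By \eqref{hyp} and convexity in $p$ we have $A_+\le C_1p$. Put $z_0=C_1+2$.
Since $\log Y(z)\ge Vz$, for $z\ge z_0$ we have
$A_-(z)\ge A_-(z_0)\ge pz_0-O(p^2)$. This gives \eqref{scalar} for $z\ge z_0$.
For $z\le z_0$,
\[
A_+-A_-=-p\la\log X+\log Y\ra+O(p^2z^2).
\]
The function $\la\log X+\log Y\ra$ vanishes at $0$ together with its
derivative, because $\la U\ra=\la V\ra$. Its second derivative is at least
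$\kappa e^{-z_0}$. This proves \eqref{scalar}. We fix such a $p$.

\emph{Step 2: one box.} Fix a box $B$, a stopping time in $[s,s+\ell^2]$ and a
site of $NI_B$. Let $\zeta$ be the law, given $\omega$, of the walker started
there. It evolves on $\Z$ by the exchange rule. Let
$\psi(y)=\sin^2(\pi y)\mathbf 1_{[0,1]}(y)$, and put
$w_i=\psi(\frac i{\ell N}-k+2)$ and $w'_j=\psi(\frac j{\ell N}-k-2)$. Define
\[
G=\frac1{\ell N}\sum_{i,j}w_iw'_j\log S_{ij},\qquad
S_{ij}=e^{-K}+\zeta_{i+1}+\dots+\zeta_j .
\]
Initially $G\ge0$. If $\zeta(NI_B^+)\le e^{-K}$ at the final time, then
$G\le-\ell N(K-\log2)/5$ at that time, for large $N$.

Fix $i$ and let $z_j=\log(S_{ij}/S_{i,j-1})$. A ring of $(j,j+1)$ multiplies
$S_{ij}$ by $X(z_j)+Y(z_{j+1})-1$, which is at least $X(z_j)Y(z_{j+1})$. Since
$X\le1\le Y$, we have $(XY)^{-p}-1\le(X^{-p}-1)+(Y^{-p}-1)$. The weights
$w_iw'_j/(\ell N)$ sum over $i$ to at most one. By Jensen's inequality, the
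contribution to $N^{-2}e^{pG}\cL_Ne^{-pG}$ of the bonds with $w'_j>0$ is
therefore at most
\[
\sum_i\frac{w_i}{\ell N}\sum_jw'_j\big(A_+(z_j)-A_-(z_{j+1})\big).
\]
The inner sum equals
\[
\sum_jw'_j(A_+-A_-)(z_j)+\sum_j(w'_j-w'_{j-1})A_-(z_j).
\]
We have $|w'_j-w'_{j-1}|\lesssim\sqrt{w'_j}/(\ell N)+(\ell N)^{-2}$. So by
\eqref{scalar} each of the $O(\ell N)$ indices $j$ contributes at most
$C(\ell N)^{-2}$. The bonds with $w_i>0$ are treated in the same way, with $U$
and $V$ exchanged, and no other bond changes $G$. Thus
\begin{equation}\label{superm}
\cL_Ne^{-pG}\le (CN/\ell)\,e^{-pG}.
\end{equation}

\emph{Step 3: several boxes.} Keep at least one eleventh of the boxes, so that
the intervals $I_B^+$ of boxes with the same $s$ are disjoint in $\T$. Choose a
starting time and site in each. The corresponding functionals $G$ are never
changed by the same ring. By \eqref{superm}, the probability that all the
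walkers end in their sets $NI_B^+$ with quenched probability at most $e^{-K}$
is bounded by
\[
\prod_B\exp\big(C\ell N-p\ell N(K-\log2)/5\big).
\]
In the definition of $R_B$ it suffices to let $t$ be $s$ or a ring time. There
are at most $N^4$ ring times, except on an event of superexponentially small
probability. A union bound over the starting times and sites costs a power of
$N$, and the lemma follows.
\end{proof}

\begin{proposition}\label{tight}
For every $\eps>0$,
\[
\lim_{\tau\downarrow0}\limsup_N\frac1N\log
\PP_N\Big(\sup_{|t-t'|\le\tau}\|h^N_t-h^N_{t'}\|>\eps\Big)=-\infty ,
\]
uniformly over initial conditions of mass at most $M$. Consequently $h^N$ is
exponentially tight, and every discontinuous path has a neighbourhood of
arbitrarily small exponential order.
\end{proposition}

\begin{proof}
Call $B$ bad if $R_B\le e^{-K}$, and let $\delta\le1/2$. By Lemma~\ref{empty},
outside an event of probability $e^{-(cK-C)\delta N+o(N)}$, each time slab
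contains fewer than $\delta/\ell$ bad boxes. Let $t,t'$ lie in one slab and put
$\Delta=h^N_{t'}-h^N_t$. In a slab $\sum_Bm_B\le6M$. By \eqref{ret}, the
integral of $|\Delta|$ over the good boxes is at most $6e^KM\ell$, and
$|\Delta|\le12e^KM\ell$ somewhere. The oscillation of $\Delta$ is at most $M$.
So $\|\Delta\|\lesssim e^KM\ell+\delta M$. Choose $\delta$ small, then $K$
large, then $\ell$ small.
\end{proof}

\section{Two particles: the mobility and the upper bound}\label{s:two}

We study arbitrary changes of measure of finite entropy, as in the weak
convergence approach to large deviations \cite{BD}. We use Girsanov's theorem
in the following form \cite{Leo}. If $H(\QQ_N|\PP_N)<\infty$, then under
$\QQ_N$ the rings have a predictable intensity
$N^2r(t,i,U,V)\,dt\,\Lambda(dU,dV)$, and
\[
H(\QQ_N|\PP_N)=N^2\,\E\int_0^T\sum_i\la\Phi(r)\ra\,dt,\qquad
\Phi(r)=r\log r-r+1 .
\]
Here and below $\E$ is the expectation under $\QQ_N$. Young's inequality gives,
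for real $F$,
\begin{equation}\label{young}
F(r-1)J\le N\Phi(r)+\frac{F^2J^2}{2N}\,e^{|FJ|/N}.
\end{equation}
Define measures $\me_N,\me'_N,\mq_N,\mb_N,\beta_N$ on $[0,T]\times\T$ as
follows. Each is $\E[\sum_iZ_i\,\delta_{i/N}]\,dt$, where $Z_i$ is respectively
\[
\eta_i^2/N,\qquad\eta_i\eta_{i+1}/N,\qquad q_i/N,\qquad
\la(r-1)J_i\ra,\qquad\la|(r-1)J_i|\ra .
\]
The measure $\mb_N$ is the current produced by the change of measure.

\subsection{Two quadratic functionals}

Let $\eps\le1/8$ and $L=\lfloor\eps N\rfloor$. For a smooth function $w(t,x)$
and an even function $K$ supported in $[-L,L]$, put
\[
W=N^{-3}\sum_{i\in\Z/N\Z}\ \sum_{j\in\Z}w\Big(t,\frac{i+j}{2N}\Big)
K(i-j)\,\eta_i\eta_j .
\]
Let $\Delta$ denote, in this subsection, the discrete Laplacian. For a
symmetric kernel $k$, the two-particle generator gives
\[
N^{-2}\cL_N\sum_{i,j}k_{ij}\eta_i\eta_j
=\sum_{i,j}\big((\Delta_i+\Delta_j)k\big)_{ij}\eta_i\eta_j
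+\sum_i(k_{ii}+k_{i+1,i+1}-2k_{i,i+1})\,q_i .
\]
For our kernel, $(\Delta_i+\Delta_j)k=(w_++w_-)\Delta K+2(w_++w_--2w)K$, where
$w_\pm$ is $w$ shifted by $\pm1/(2N)$.

First take $K(i)=(L-|i|)_+^2/(2L)$. Then $\Delta K=-2\delta_0+2\varphi_L$, where
$\varphi_L$ is the probability with $\varphi_L(i)=1/(2L)$ for $|i|<L$ and
$\varphi_L(\pm L)=1/(4L)$. Also $2K(0)-2K(1)=2-1/L$. We get $W=O(\eps)$,
$\partial_tW=O(\eps)$ and
\begin{equation}\label{W1}
\cL_NW=\frac1N\sum_iw\,\big[(2-\tfrac1L)q_i-4\eta_i^2\big]
+\frac4N\sum_{i,j}w\,\varphi_L(i-j)\eta_i\eta_j+O(\eps).
\end{equation}
Next take $K=\delta_0$. Then $W$ and $\partial_tW$ are $O(1/N)$, and
\begin{equation}\label{W2}
\cL_NW=\frac1N\sum_iw\,\big[2q_i-4\eta_i^2+4\eta_i\eta_{i+1}\big]+O(1/N).
\end{equation}
The error terms are uniform over configurations of mass at most $M$.

Write $\mu^N_\eps(t,x)=\pi^N_t([x-2\eps,x+2\eps])$. In both cases $K$ is
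$1$-Lipschitz, and $|J_i|\le N\mu^N_\eps(t,i/N)$. So a ring of $(i,i+1)$
changes $W$ by at most
$CN^{-2}|J_i|\,\mu^N_\eps\,(|w|+\eps\|\partial_xw\|_\infty)$. Under $\QQ_N$,
the drift of $W$ thus has an additional term of size at most
\begin{equation}\label{extra}
C\sum_i\mu^N_\eps(t,i/N)\,\big(|w(t,i/N)|+\eps\|\partial_xw\|_\infty\big)\,
\la|(r-1)J_i|\ra .
\end{equation}

\begin{lemma}\label{L2}
Let $\vartheta\le T$ be a stopping time such that $\mu^N_\eps\le m$ before
$\vartheta$. Then, with $C$ depending only on $\Lambda$, and $C_\eps$
independent of $N$ and $\QQ_N$,
\[
\E\int_0^\vartheta\frac1N\sum_i\eta_i^2\,dt\le
C_\eps+Cm\,\E\int_0^\vartheta\sum_i\la|(r-1)J_i|\ra\,dt .
\]
\end{lemma}

\begin{proof}
Use Dynkin's formula with \eqref{W1}, \eqref{extra} and $w=1$. By \eqref{q},
$\sum_i(2q_i-4\eta_i^2)\le-2\kappa\sum_i\eta_i^2$. The second sum in \eqref{W1}
is $O(M^2/\eps)$.
\end{proof}

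For a continuous path $h$, let
\[
\mu(t,x)=\pi_t(\{x\}),\qquad \Sigma=\{\mu>0\}.
\]
The function $\mu$ is upper semicontinuous, and $\Sigma$ has Lebesgue measure
zero.

\begin{lemma}\label{limit}
Let $h$ be continuous, and let $\QQ_N$ be supported on
$\{d(h^N,h)\le\delta_N\}$ with $\delta_N\to0$. Suppose that $\me_N$ and
$\beta_N$ have bounded mass on $[0,T']\times\T$. Let $\me,\me',\mq,\mb,\beta$
be weak limits on this set along a subsequence. Then on $[0,T']\times\T$:
\begin{itemize}
\item[a)] $\partial_xh=\rho\in L^2$ and $\partial_th=\partial_x\rho-\mb$;
\item[b)] $\mq=2\sigma\rho^2\,dx\,dt$ on the complement of $\Sigma$;
\item[c)] $\me\le C\mu\beta$ on $\Sigma$, with $C$ depending only on $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, the $L^2$ norms of the local averages of $\pi$ are bounded
in terms of the mass of $\me$. So $\partial_xh=\rho\in L^2$. The drift of $h_i$
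is $N(\eta_{i+1}-\eta_i)-N\la(r-1)J_i\ra$. Testing against a smooth function
and taking expectations gives a).

By \eqref{mono}, $\mu^N_\eps(t,x)\le\pi_t([x-4\eps,x+4\eps])+o(1)$ uniformly,
for $\eps\le1/8$. The function on the right is upper semicontinuous and
decreases to $\mu$ as $\eps\downarrow0$. Therefore:
\begin{equation}\label{principle}
\text{\parbox{0.8\textwidth}{in an upper bound for an integral against $\me_N$,
$\mq_N$ or $\beta_N$, a weight $\mu^N_\eps$ or $|J_i|/N$ may be replaced by
$\mu$ when $N\to\infty$ and then $\eps\to0$.}}
\end{equation}
Apply Dynkin's formula on $[0,T']$ to the two functionals $W$. The second sum
in \eqref{W1} converges to $4\iint w\rho^2$ when $N\to\infty$ and then
$\eps\to0$. Since $w$ is arbitrary, we obtain the inequalities between measures
\[
|2\mq-4\me+4\rho^2|\le C\mu\beta,\qquad |2\mq-4\me+4\me'|\le C\mu\beta .
\]
Moreover $\mq=(2-\kappa)\me-2\la UV\ra\me'$. On $\Sigma$ the first inequality
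gives $2\kappa\me\le C\mu\beta$, which is c). Off $\Sigma$ both right-hand
sides vanish. Hence there $\me'=\rho^2$ and
$\kappa\me=(2-2\la UV\ra)\rho^2$, and $\mq=2(\me-\rho^2)=2\sigma\rho^2$ by
\eqref{sigma}.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{upper}
For every continuous path $h$ we have $I(h)\le I^+(h)$.
\end{proposition}

\begin{proof}
Assume $I^+=I^+(h)<\infty$, so that $h$ starts at $h_0$. Choose a subsequence
and $\delta_N\to0$ such that $A_N=\{d(h^N,h)\le\delta_N\}$ has probability at
least $e^{-NI^+-o(N)}$. Let $\QQ_N=\PP_N(\cdot|A_N)$. Its entropy is at most
$NI^++o(N)$. Write $|\cdot|$ for total mass. By \eqref{young}, for
$0<\theta\le1$,
\[
|\beta_N|\le\theta^{-1}(I^++o(1))+C\theta e^{M}|\me_N| .
\]
For small $\theta$, this and Lemma~\ref{L2} (with $m=M$) show that $|\me_N|$
and $|\beta_N|$ are bounded. So Lemma~\ref{limit} applies with $T'=T$.

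\emph{Step 1: the current off $\Sigma$.} By \eqref{young} and
\eqref{principle},
\[
\int F\,d\mb\le I^++\frac12\int F^2e^{|F|\mu}\,d\mq
\]
for continuous $F$, and hence for bounded Borel $F$. If $F$ vanishes on
$\Sigma$, the last term equals $\sigma\iint F^2\rho^2$. By the Riesz
representation theorem, $\mb=\rho g\,dx\,dt$ off $\Sigma$, with
$\iint g^2\le4\sigma I^+$. It remains to show that $\mb$ vanishes on $\Sigma$
for $0<t<T$.

\emph{Step 2: covering $\Sigma$.} Fix $a>0$ and consider the closed set
$\Sigma_a=\{\mu\ge a\}$. Let $\mathcal B$ be the family of boxes contained in
$[0,T]\times\T$ which meet $\Sigma_a$. We claim that $\ell|\mathcal B|\to0$
along a suitable sequence of sizes $\ell\to0$ and offsets $t_0$.

Fix a large $K$ and put $a'=ae^{-K}/4$. Consider first the boxes of
$\mathcal B$ with $\pi_{s+\ell^2}(I_B^+)<a'$. On $A_N$, for large $N$, each of
them has $m_B\le2a'$ and $\pi^N_t(I_B)\ge a/2$ at some time of the box. So
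$R_B\le e^{-K}$ by \eqref{ret}. By Lemma~\ref{empty}, the number of these boxes
is at most $I^+/((cK-C)\ell)$.

For almost every offset, $\pi_t$ is absolutely continuous at all the grid times
$t_i$. For each remaining box, Cauchy--Schwarz gives, at its final time,
\[
\int_{I_B^+}\rho^2\mathbf 1_{\{\rho>a'/(10\ell)\}}\,dx\ge\frac{a'^2}{20\ell}.
\]
So $\ell$ times the number of these boxes is at most
$Ca'^{-2}\sum_i\ell^2\int\rho_{t_i}^2\mathbf 1_{\{\rho_{t_i}>a'/(10\ell)\}}dx$.
The average of this quantity over the offset is
$Ca'^{-2}\iint\rho^2\mathbf 1_{\{\rho>a'/(10\ell)\}}$, which tends to zero with
$\ell$. Letting $\ell\to0$ and then $K\to\infty$ proves the claim.

\emph{Step 3: $\Sigma$ carries no current.} Take smooth $\zeta_\ell$ with
values in $[0,1]$, equal to $1$ on the boxes of $\mathcal B$ and supported in
the union of the tripled boxes. We can build it from one bump function for each
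box, so that
\[
\iint|\partial_t\zeta_\ell|\lesssim\ell|\mathcal B|,\qquad
\iint\rho\,|\partial_x\zeta_\ell|\lesssim M\ell|\mathcal B| .
\]
Let $F$ be smooth with compact support in $(0,T)\times\T$. On the support of
$F$ we have $\zeta_\ell\to\mathbf 1_{\Sigma_a}$ pointwise. Since $h-h_0$ is
bounded, Lemma~\ref{limit}\,a) gives
\[
\int_{\Sigma_a}F\,d\mb=\lim\int F\zeta_\ell\,d\mb
=\lim\iint\big[(h-h_0)\,\partial_t(F\zeta_\ell)
-\rho\,\partial_x(F\zeta_\ell)\big]=0 .
\]
Since $a$ is arbitrary, $h$ solves \eqref{skel} and $I(h)\le I^+$.
\end{proof}

\section{The lower bound for smooth paths}\label{s:low}

\begin{proposition}\label{lower}
Let $h^*$ be smooth on $[0,T]\times\R$, start at $h_0$, and have density
$\rho^*>0$. Then $I^-(h^*)\le I(h^*)$.
\end{proposition}

\begin{proof}
Write the equation of $h^*$ as
$\partial_th^*=\partial_x\rho^*-2\sigma F\rho^{*2}$. Then $F$ is smooth and
$I(h^*)=\sigma\iint F^2\rho^{*2}$. Fix a small $\delta>0$, and let $\vartheta$
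be the minimum of $T$ and the first time at which $\|h^N_t-h^*_t\|\ge\delta$.
Let $\tilde\PP_N$ be the law with $r=\tilde r$, where
\[
\tilde r=\exp\big(F(t,i/N)J_i/N\big)\ \text{ for }t\le\vartheta,\qquad
\tilde r=1\ \text{ afterwards}.
\]
Then $|\tilde r-1|\le C_F|J_i|/N$, with $C_F$ independent of $\delta$. Take
$\eps=\sqrt\delta$. By \eqref{mono}, $\mu^N_\eps\lesssim\sqrt\delta$ before
$\vartheta$. For small $\delta$, Lemma~\ref{L2} therefore bounds the
$\tilde\PP_N$-expectation of $\int_0^\vartheta N^{-1}\sum_i\eta_i^2\,dt$, and
so $H(\tilde\PP_N|\PP_N)=O(N)$. By the entropy inequality and
Proposition~\ref{tight}, $h^N$ is tight under $\tilde\PP_N$, and its limit
points are carried by continuous paths.

Let $h$ be in the support of a limit point. Along the corresponding
subsequence, choose $\delta_N\to0$ so slowly that
$A_N=\{d(h^N,h)\le\delta_N\}$ has $\tilde\PP_N(A_N)\ge1/N$. Let
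$\QQ_N=\tilde\PP_N(\cdot|A_N)$, so that $H(\QQ_N|\tilde\PP_N)=o(N)$. Let
$T'\in(0,T]$ be maximal such that $\|h_t-h^*_t\|\le\delta/2$ on $[0,T']$. On
$A_N$ we have $\vartheta\ge T'$ for large $N$. We now work on $[0,T']$.

Apply \eqref{young} to $r/\tilde r$, where $r$ is the intensity under $\QQ_N$.
For $0<\theta\le1$ we get
\begin{equation}\label{close}
\E\int\sum_i\la|(r-\tilde r)J_i|\ra\,dt\le\theta^{-1}o(1)+C_F\theta|\me_N| .
\end{equation}
With $\theta=1$ this gives $|\beta_N|\le o(1)+C_F|\me_N|$. By Lemma~\ref{L2},
both masses are bounded if $\delta$ is small. Letting $\theta\to0$, we see that
the left side of \eqref{close} tends to zero. Hence the limits in
Lemma~\ref{limit} satisfy $\beta\le C_F\me$. Since $\mu\lesssim\sqrt\delta$,
part c) of that lemma forces $\me(\Sigma)=0$. Finally
$\la(\tilde r-1)J_i\ra=N^{-1}F\la J_i^2(1+O(|J_i|/N))\ra$, so by
\eqref{principle}
\begin{equation}\label{bq}
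\mq=2\sigma\rho^2,\qquad \mb=F\mq=2\sigma F\rho^2 .
\end{equation}
The periodic function $D=h-h^*$ satisfies $|D|\lesssim\sqrt\delta$ by
monotonicity, and $D_x\in L^2$. By \eqref{bq},
\[
\frac12\frac d{dt}\int D^2=-\int D_x^2-2\sigma\int FDD_x(2\rho^*+D_x)
\lesssim\int D^2
\]
for small $\delta$. Therefore $h=h^*$ on $[0,T']$, and then $T'=T$.

We may thus take $h=h^*$ above. Since $\QQ_N$ is supported on $A_N$,
\begin{align*}
-\log\PP_N(A_N)&\le H(\QQ_N|\PP_N)
=o(N)+N^2\,\E\int\sum_i\la r\log\tilde r-\tilde r+1\ra\,dt\\
&=o(N)+N\int F\,d\mb_N
-N^2\,\E\int\sum_i\big\la e^{FJ_i/N}-1-FJ_i/N\big\ra\,dt .
\end{align*}
By \eqref{principle} and \eqref{bq}, the right side divided by $N$ tends to
$\int F\,d\mb-\frac12\int F^2d\mq=I(h^*)$. The argument applies to any
subsequence, which proves the proposition.
\end{proof}

\section{Approximation of paths of finite action}\label{s:dens}

This section is deterministic, and its goal is the following result.

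\begin{theorem}\label{density}
Let $h_0$ be smooth with $\rho_0>0$, and let $I(h)<\infty$. There are smooth
paths $h^{(n)}$, starting at $h_0$ and with positive density, such that
$d(h^{(n)},h)\to0$ and $\limsup_nI(h^{(n)})\le I(h)$.
\end{theorem}

The path $(1-\delta)h+\delta h^\fr$ solves \eqref{skel} with a drift bounded in
modulus by $|g|$. We may therefore assume that $\pi_t\ge\delta\,dx$ for all $t$,
with a new constant $\delta>0$. We extend $h$ by $h_0$ to $t\in[-1,0]$ and by
the heat flow to $t\in[T,T+1]$. Then \eqref{skel} holds on $(-1,T+1)$ with
$\rho,g\in L^2$.

\subsection{The equation for the logarithm of the density}

\begin{lemma}\label{log}
Let $u=\log\rho$. Then $u_x\in L^2$. With $v=g-u_x$ we have
$\partial_th=-\rho v$ and
\begin{equation}\label{ueq}
u_t+v_x+vu_x=0\quad\text{in distributions.}
\end{equation}
\end{lemma}

\begin{proof}
For a smooth positive $m$ on $\T$ put $K(m,t)=\int m\log(m/\rho_t)\,dx$. This
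is bounded in $t$. We first show that if $m_t>0$ is smooth and
$\partial_tm+\partial_xk=0$, then
\begin{equation}\label{KL}
K(m_{t'},t')\le K(m_t,t)+\frac14\int_t^{t'}\!\!\int m
\Big(\frac{k+m_x}m-g\Big)^2 .
\end{equation}
Normalize both masses to one. We use the superposition principle
\cite[Theorem 2.5]{Tre}: a weakly continuous probability solution of a
Fokker--Planck equation, whose coefficients are integrable against it, is the
flow of marginals of a solution of the martingale problem. Since
$\rho g\in L^1$, we get a law $P$ of a weak solution of $dX=g\,dt+\sqrt2\,dW$
with marginals $\pi$. Let $Q$ be the diffusion with the smooth drift
$\tilde g=(k+m_x)/m$ and marginals $m$. Let $\vartheta_n$ be the time at which
$\int(\tilde g-g)^2(X)$ exceeds $n$. Modify $P$ by changing its initial law to
$m_t$ and, by Girsanov's theorem, its drift to $\tilde g$ up to $\vartheta_n$.
The resulting law $Q_n$ agrees with $Q$ up to $\vartheta_n$, so $H(Q_n|P)$ is
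at most the right side of \eqref{KL}. As $g\in L^2$ and $m$ is bounded,
$Q(\vartheta_n\le t')\to0$, so $Q_n\to Q$. Projection onto time $t'$ and lower
semicontinuity of the entropy give \eqref{KL}.

Now fix smooth functions $m(x)>0$ and $k(t,x)$. Apply \eqref{KL} on
$[s,s+\tau]$ to $m_t=m+(s+\tau-t)k_x(s,\cdot)$. Multiply by $\zeta(s)/\tau$,
where $\zeta\ge0$ is smooth with compact support, integrate in $s$, and let
$\tau\to0$. We get
\begin{equation}\label{KL2}
\iint\zeta'mu\le\iint\zeta\Big[k_x(\log m-u)
+\frac m4\Big(\frac{k+m_x}m-g\Big)^2\Big].
\end{equation}
Taking $m=1$ and $\zeta\uparrow1$ with $\int|\zeta'|\le2$ gives
$\iint k_xu\le C+\frac14\iint(k-g)^2$ for all $k$. So $u_x\in L^2$, and
$\partial_th=-\rho v$.

Integrate the first term on the right of \eqref{KL2} by parts, and let $k$ tend
to $m(v-u_x)+m_x$ in $L^2$. This yields
\[
\iint\zeta'mu\le\iint\zeta\,(mvu_x-vm_x).
\]
The time-reversed path solves \eqref{skel} with the drift $u_x-v\in L^2$, and
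it gives the opposite inequality. The products $\zeta m$ span a dense set of
test functions, so \eqref{ueq} follows.
\end{proof}

\subsection{The cost of joining two profiles}

Consider two height functions with positive densities $a,b\in H^1(\T)$ and the
same mass. Let $\Delta$ be the first minus the second, so that $\Delta'=a-b$.
For $\tau>0$ define
\[
m=\frac{ab}{a+b},\qquad f^2=\frac{\Delta^2/\tau+(a-b)^2}{m^2},\qquad
\lambda=\frac{|a'|}a+\frac{|b'|}b,
\]
and
\[
\cD=\int_\T\big[\log(1+f^2)+\tau\lambda^2\big]\,dx .
\]
The next two lemmas show that $\cD$ is comparable to the cost of passing from
the first profile to the second in time $\tau$, once $\tau\int\lambda^2$ is
included in that cost.

\begin{lemma}\label{below}
For $s<s+\tau$, both outside a null set, the quantity $\cD$ associated with
$h_s$ and $h_{s+\tau}$ satisfies
\[
\cD\le CE,\qquad
E:=\int_s^{s+\tau}\!\!\int(v^2+u_x^2)\,dx\,dt+\tau\int\lambda^2dx ,
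\]
with a universal constant $C$.
\end{lemma}

\begin{proof}
For $t\in[s,s+\tau]$ put
\[
y=\frac{h_s-h_t}{\sqrt\tau\,(\rho+a)},\qquad z=\log\frac\rho a,\qquad
p=\frac\rho{\rho+a},\qquad \Theta(y)=\log(1+y^2).
\]
Let $G(t)=\int[\Theta(y)+\log\cosh z]\,dx$, so that $G(s)=0$. At $t=s+\tau$,
\[
f^2=y^2(2+2\cosh z)^2+4(\cosh^2z-1)\le16\big[(1+y^2)\cosh^2z-1\big].
\]
Hence $\int\log(1+f^2)\le32\,G(s+\tau)$.

We have $y_t=pv/\sqrt\tau-yp\,u_t$. So by \eqref{ueq},
\[
G'=\int v\Big[\frac{p\Theta'}{\sqrt\tau}+(yp\Theta'-\tanh z)\,u_x
-\partial_x(yp\Theta'-\tanh z)\Big]dx .
\]
To justify this, mollify $u$ and $h$ in $x$ and pass to the limit in the
time-integrated identity. This is legitimate because the integrand of $G$ has
bounded first and second derivatives in $(u,h)$, while $vu_x,\rho v\in L^1$ and
$v,u_x,\rho\in L^2$.

Let $\lambda_t=|u_x|+|a'|/a$. Then $|z_x|,|p_x|\le\lambda_t$ and
$|y_x|\le\tau^{-1/2}+|y|\lambda_t$. The functions $y\Theta'$ and
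$y(y\Theta')'$ are bounded, and $|\Theta'|+|(y\Theta')'|\lesssim\sqrt\Theta$.
Therefore
\[
|G'|\lesssim\int|v|\big(\lambda_t+\sqrt{\Theta/\tau}\,\big)
\lesssim\int(v^2+\lambda_t^2)+G/\tau .
\]
Gronwall's lemma completes the proof.
\end{proof}

\begin{lemma}\label{above}
There are universal constants $\tau_0,C$ with the following property. If
$\tau\le\tau_0$ and $\cD\le1$, the two profiles are joined in time $\tau$ by a
path which lies pointwise between them, and whose density $\hat\rho$ and
current $\hat\jmath$ satisfy $m/2\le\hat\rho\le\sup\hat\rho<\infty$ and
\[
\iint\frac{\hat\jmath^{\,2}+\hat\rho_x^2}{\hat\rho^2}\,dx\,dt\le C\cD .
\]
\end{lemma}

\begin{proof}
Divide $x$ and the heights by $\sqrt\tau$, and $t$ by $\tau$. Both sides of the
inequality scale in the same way. So we may take $\tau=1$, on a circle of large
length on which $\log(1+f^2)$ has average at most one. Put $w=\sqrt{1+f^2}$.
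Since $\frac12\min(a,b)\le m\le\min(a,b)$ and $|m'|\le\lambda m$, we have
\begin{equation}\label{wbound}
a+b\lesssim wm,\qquad |w'|\lesssim(1+\lambda)w,\qquad
(f/w)^2\le\log(1+f^2).
\end{equation}

\emph{Step 1: a partition of the circle.} Let $\eps_0$ be a small universal
constant. By Jensen's inequality $\int dx/w$ is large if $\tau_0$ is small. So
there is $\eps\in[\eps_0/2,\eps_0]$ for which $\eps\int dx/w$ is an integer
$n\ge3$. Let $\theta$, with values in $\R/n\Z$, satisfy $\theta'=\eps/w$. Let
$\chi_k=\chi(\theta-k)$ be a partition of unity, where $\chi\ge0$ is a fixed
smooth function supported in $[-1,1]$. Then
\begin{equation}\label{chi}
|\chi_k'|\lesssim\eps/w,\qquad|\chi_k''|\lesssim(1+\lambda)/w .
\end{equation}
Let $L_k\ge1$ be the length of the arc $I_k=\{|\theta-k|\le1\}$, and put
\[
E_k=\int_{I_k}\big[\log(1+f^2)+\lambda^2\big]dx,\qquad\text{so that}\quad
\sum_kE_k=2\cD .
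\]
The average of $1/w$ on $I_k$ is $2/(\eps L_k)$. Jensen's inequality gives
$L_k\log(\eps L_k/2)\le E_k/2$. Together with \eqref{wbound}, this yields
\begin{equation}\label{Lk}
L_k\log(2+L_k)\lesssim1+E_k,\qquad\sup_{I_k}\log w\lesssim1+E_k .
\end{equation}

\emph{Step 2: one front on each arc.} Put $c=c_k=C_1(1+E_k)$, with $C_1$ a
large universal constant, and $A=c^2/4$. Choose a smooth cutoff $\varphi$ with
values in $[0,1]$ and $|\varphi'|\le2$, equal to $1$ on $[1-A,A-1]$ and
supported in $[-A,A]$. Let $S$ increase from $0$ to $1$ with
$S'(\xi)$ proportional to $\varphi(\xi)/\cosh\xi$. Then
$S'+|S''|\lesssim e^{-|\xi|}$ everywhere, and
$\min(S,1-S,S')\gtrsim e^{-|\xi|}$ for $|\xi|\le A-2$.

Fix $x_k\in I_k$, and define on $[0,1]\times I_k$
\[
y=\frac{c\Delta}{a+b},\qquad\psi=\frac y{\sqrt{1+y^2}},\qquad
\xi_k=c^2\big(t-\tfrac12\big)-c\int_{x_k}^x\psi\,dx',\qquad S_k=S(\xi_k).
\]
Thus the front moves in the direction in which energy has to be transported.
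Since $c\ge4L_k$, we have $S_k=0$ at $t=0$ and $S_k=1$ at $t=1$. Set
\[
\rho_k=(1-S_k)a+S_kb+c\,\Delta\psi\,S'(\xi_k).
\]
The last term is nonnegative, so $\rho_k\ge m$. Moreover
\begin{equation}\label{key}
(a+b+c|\Delta|)\,e^{-|\xi_k|}\lesssim\rho_k .
\end{equation}
For $|\xi_k|\le A-2$ this follows from the lower bounds on $S$, $1-S$ and $S'$,
because $|\psi|\ge1/\sqrt2$ where $c|\Delta|\ge a+b$. For $|\xi_k|>A-2$ the
left side is $O(cwme^{-A})$, which is $O(m)$ by \eqref{Lk}.

We have $|y_x|\le c|a-b|/(a+b)+|y|\lambda$, and hence
$|c\Delta\psi_x|\lesssim c|a-b|+(a+b)\lambda$. Differentiating $\rho_k$ and
using \eqref{key} gives
\begin{equation}\label{rhok}
|\partial_x\rho_k|\lesssim\lambda\rho_k
+c\,(|a-b|+c|\Delta|)\,e^{-|\xi_k|}.
\end{equation}

\emph{Step 3: gluing.} The path is the first profile minus
$\Delta\sum_k\chi_kS_k$. Its density and current are
\[
\hat\rho=\sum_k\chi_k\rho_k-\Delta\sum_k\chi_k'S_k,\qquad
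\hat\jmath=\Delta\sum_k\chi_kc_k^2S'(\xi_k).
\]
By \eqref{chi}, the second term of $\hat\rho$ is at most $m/2$ in modulus if
$\eps_0$ is small. So $\hat\rho\ge\frac12\sum_k\chi_k\rho_k\ge m/2$.

In $\hat\rho_x$, write $\sum_k\chi_k'\rho_k=\sum_k\chi_k'(\rho_k-a)$. By
\eqref{chi}, all the terms containing a derivative of $\chi_k$ are then
$O\big(m(f/w)(1+\lambda+c_ke^{-|\xi_k|})\big)$. The other terms, and
$\hat\jmath$, are bounded through \eqref{rhok}. We compare them with $\hat\rho$
in two ways, using \eqref{key} and using $\hat\rho\ge m/2$. The result is
\[
\frac{|\hat\jmath|+|\hat\rho_x|}{\hat\rho}\lesssim\lambda+\sum_k
\mathbf 1_{I_k}\Big[\frac fw\big(1+c_ke^{-|\xi_k|}\big)
+c_k\min\big(1,c_kfe^{-|\xi_k|}\big)\Big].
\]
Square and integrate in $t$, with $dt=d\xi_k/c_k^2$. Since
$\int_\R\min(1,Re^{-|\xi|})^2d\xi\lesssim\log(1+R^2)$ for $R\ge0$, we obtain
\[
\iint\frac{\hat\jmath^{\,2}+\hat\rho_x^2}{\hat\rho^2}
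\lesssim\cD+\sum_k\int_{I_k}\log(1+c_k^2f^2)\,dx .
\]
If $E_k\le1$, then $c_k\lesssim1$ and the $k$-th integral is $O(E_k)$. If
$E_k>1$, it is at most $E_k+2L_k\log c_k\le E_k+2L_k\log L_k+2c_k$, which is
$O(E_k)$ by \eqref{Lk}. Summing over $k$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{density}}

Consider a time grid $t_i$ of mesh $\tau$. By averaging over its offset, we can
choose grids with $\tau\to0$ which avoid the null set of Lemma~\ref{below} and
have the following property. The two step functions equal to $u_x(t_i)$ and to
$u_x(t_{i+1})$ on $[t_i,t_{i+1})$ converge to $u_x$ in $L^2$. We use the steps
which meet $[0,T+\tau]$.

Let $E_i$ be the quantity $E$ of Lemma~\ref{below} for the $i$-th step. The
step functions $E_i/\tau$ are uniformly integrable. Fix $\Gamma$, and call a
step \emph{good} if $E_i\le\Gamma\tau$ and \emph{bad} otherwise. Then
$\max_iE_i\to0$ as $\tau\to0$, and $\sum_{\rm bad}E_i\le\omega(\Gamma)$, where
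$\omega(\Gamma)\to0$ as $\Gamma\to\infty$.

We define a path $\hat h$ which agrees with $h$ at the grid times. On bad steps
we use Lemma~\ref{above}, and on good steps linear interpolation. In each step
$\hat h$ lies pointwise between its endpoints, so $\hat h\to h$ uniformly. Let
$\hat g=(\hat\jmath+\hat\rho_x)/\hat\rho$. By Lemmas~\ref{below} and
\ref{above}, the bad steps contribute $O(\omega(\Gamma))$ to $\iint\hat g^2$.

Consider a good step $[s,s+\tau]$, with $a,b,\Delta$ as above. Constants may
now depend on $\Gamma$, $\delta$ and $M$. The densities $a,b$ are bounded
below, and bounded in $H^1$. The function $D=h_s-h_t$ satisfies $D_x=a-\rho$
and
\[
\frac12\frac d{dt}\int D^2=-\int D_x^2+\int D\,(ag-a')-\int DD_x\,g .
\]
Let $\bar D$ be the supremum of $|D|$ on the step. Since $\iint g^2\lesssim\tau$
on the step,
\[
\sup_t\int D^2+\iint D_x^2\lesssim\tau^2+\tau\bar D^2 .
\]
Also $D_x\le a\lesssim1$, so $\min(\bar D^2,\bar D^3)\lesssim\sup_t\int D^2$.
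For small $\tau$ we conclude that
\begin{equation}\label{good}
\bar D\lesssim\tau^{2/3},\qquad\iint(\rho-a)^2\lesssim\tau^2 .
\end{equation}
With the $H^1$ bound, this shows that $b/a\to1$ uniformly over the good steps.

Let $\bar v$ be the time average of $v$ over the step, and write
\[
\frac\Delta{\tau a}=\bar v+R,\qquad
R=\frac1{\tau a}\int_s^{s+\tau}(\rho-a)\,v\,dt .
\]
By \eqref{good}, $\int|R|\,dx\lesssim\tau^{1/2}$ and
$|\Delta|/(\tau a)\lesssim\tau^{-1/3}$. Therefore
\[
\int R^2dx\le C\tau^{1/6}-\int R\,\bar v\,dx .
\]
Set $R=0$ on bad steps. The last inequality shows that $R$ is bounded in
$L^2(dx\,dt)$. As $R\to0$ in $L^1$, it tends to zero weakly in $L^2$. As
$\bar v\to v$ strongly, the same inequality gives $R\to0$ strongly in $L^2$.

On a good step $\hat\jmath=\Delta/\tau$, and $\hat\rho_x/\hat\rho$ is pointwise
a convex combination of $u_x(s)$ and $u_x(s+\tau)$. It follows that the $L^2$
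norm of $\hat g-g$ over the good steps tends to zero. Shift time by at most
$\tau$, so that the first grid time becomes $0$. Then $\hat h$ starts at $h_0$,
and
\[
\limsup_{\tau\to0}I(\hat h)\le I(h)+C\omega(\Gamma),
\]
with $C$ independent of $\Gamma$.

It remains to smooth $\hat h$. Its density is bounded above and below, so
$\hat\rho\hat g\in L^2$. Extend $\hat h-h^\fr$ by zero to negative times,
convolve it with a space-time mollifier supported in $\{t>0\}$, and add
$h^\fr$. The resulting paths are smooth, start at $h_0$, and converge to
$\hat h$. Their densities converge in measure to $\hat\rho$, and they stay
bounded below because $\partial_xh^\fr$ is uniformly continuous. In their
equation \eqref{skel} the term $\rho g$ is the mollification of
$\hat\rho\hat g$, which converges in $L^2$. So their actions converge to
$I(\hat h)$. A diagonal argument finishes the proof. \qed

\section{Proof of the main theorem and examples}\label{s:end}

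\begin{proof}[Proof of Theorem \ref{main}]
Proposition~\ref{upper} gives $I\le I^+$. If $h_0$ is smooth with positive
density, then Proposition~\ref{lower}, Theorem~\ref{density} and lower
semicontinuity of $I^-$ give $I^-\le I$.

For general $h_0$ we use a time reversal, as in \cite{BLM}. Let $I(h)<\infty$.
Let $h^{s}$ follow $h^\fr$ on $[0,s]$, retrace it on $[s,2s]$, and then follow
$h$. The retraced part has drift $2\partial_x\log\rho^\fr$, so
\[
I(h^{s})-I(h)\le\frac1\sigma\int_0^s\!\!\int(\partial_x\log\rho^\fr)^2
\le\frac1\sigma\Big(\int\log\rho^\fr_s\,dx-\int\log\rho_0\,dx\Big).
\]
The right side tends to zero with $s$, because $\pi\mapsto\int\log\rho$ is
weakly upper semicontinuous. By Propositions~\ref{tight} and \ref{upper}, $h^N$
converges in probability to $h^\fr$. The profile $h^\fr_s$ is smooth with
positive density, and the smooth case holds for every sequence of initial
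conditions converging to it. The Markov property at time $s$ thus gives
$I^-(h^{s})\le I(h^{s})$. Letting $s\to0$ we get $I^-(h)\le I(h)$.

So $I^+=I^-=I$ on continuous paths, and discontinuous paths have infinite rate
by Proposition~\ref{tight}. Equality of the local exponents gives the weak
large deviation principle \cite[Theorem 4.1.11]{DZ}. Exponential tightness
gives the full principle, and shows that $I$ is good \cite[Lemma 1.2.18]{DZ}.
\end{proof}

\subsection{The KMP model}

Here $\la(U-V)^2\ra=\kappa=2/3$, so $\sigma=1$, and \eqref{hyp} holds for any
$\alpha<1$. Theorem~\ref{main} is then the large deviation principle proposed
in \cite{BGL}, on the ring and extended to the current. It also covers the
process in equilibrium.

\begin{corollary}
Start the KMP model from independent exponential energies of mean one, with the
normalization $\int_0^1(h^N_0(x)-x\,\pi^N_0(\T))\,dx=0$. Then $h^N$ satisfies
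the large deviation principle with speed $N$. On paths normalized in the same
way, the good rate function is
\[
\pi_0(\T)-1-\int_\T\log\rho_0\,dx+I(h),
\]
where $I$ is computed with the initial value of $h$.
\end{corollary}

\begin{proof}
The measure $\pi^N_0$ satisfies the large deviation principle with the good
rate function $\pi(\T)-1-\int\log\rho$, see \cite{LS}. The normalized height is
a continuous function of it. Where this rate is finite, Theorem~\ref{main}
applies to every sequence of initial conditions converging to $h_0$. So the
local bounds hold uniformly on shrinking neighbourhoods of $h_0$, and the two
exponents add. Exponential tightness follows from the uniformity in
Proposition~\ref{tight}.
\end{proof}

\subsection{Other exchange models}

In each example $\Lambda$ is normalized so that $\la U\ra=1$.
\begin{itemize}
\item[a)] \emph{General redistribution.} Let $(U,V)=(1-p,p)$, where $p$ is
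non-constant, symmetric about $1/2$, and has a finite negative moment. Then
$\sigma=\E(2p-1)^2/(2\,\E\,p(1-p))$. For the Beta$(a,a)$ law, $\sigma=1/a$.
\item[b)] \emph{Immediate exchange.} Let $U,V$ be independent with the same
non-degenerate law, and let $1-U$ have a finite negative moment. Then
$\sigma=\mathrm{Var}(U)/\E\,U(1-U)$.
\item[c)] \emph{Transfer of a fixed fraction.} Let
$\Lambda=\theta^{-1}(\delta_{(\theta,0)}+\delta_{(0,\theta)})$ with
$0<\theta<1$. A move cannot in general be undone by a single move, so detailed
balance fails. Nevertheless \eqref{mft} holds, with
$\sigma=\theta/(1-\theta)$.
\end{itemize}

\begin{remark}
The theorem concerns closed rings and continuous energies. We have not treated
boundary reservoirs, or particle models such as the inclusion process. The last
condition in \eqref{hyp} is used in Lemma~\ref{empty}, where it ensures that
moving energy leaves a fraction of itself behind.
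\end{remark}

\end{document}
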